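# The sign of the Euler characteristic of aspherical Kähler threefolds, and Kollár's conjecture in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every aspherical compact Kähler threefold has nonpositive Euler characteristic. This is the Hopf–Thurston conjecture for Kähler manifolds of real dimension six. We also prove Kollár's conjecture that $\chi(X,K_X)\ge0$ for projective threefolds with generically large fundamental group. Neither result assumes linearity, residual finiteness or any curvature condition. In all dimensions, we prove the Singer conjecture for aspherical compact Kähler manifolds for which the finite cyclic central extensions of the fundamental group are sofic.

## 1. Introduction

A smooth $n$-dimensional closed subvariety $X$ of an algebraic torus satisfies $(-1)^n\chi(X)\ge0$. Budur and Wang [BW] showed that this can fail for singular subvarieties. Later work [LMW, AW] placed this inequality within a general problem: when does a large fundamental group force the sign of an Euler characteristic? There are three main conjectures.

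* **Hopf–Thurston.** A closed aspherical $2n$-manifold $X$ satisfies $(-1)^n\chi(X)\ge0$.
* **Singer.** The $L^2$-Betti numbers of such a manifold vanish outside degree $n$.
* **Kollár** [Ko, Conjecture 18.12.1]. A smooth complex projective variety with generically large fundamental group satisfies $\chi(X,K_X)\ge0$.

Here *generically large* means that $\pi_1(Z^{\rm norm})$ has infinite image in $\pi_1(X)$ for every positive-dimensional subvariety $Z$ through a very general point.

### Previous results

Gromov [G2] proved the Singer conjecture when the Kähler form has a bounded primitive on the universal cover. Cao–Xavier [CX] and Jost–Zuo [JZ] allowed primitives of linear growth. Arapura [Ar] proved $L^2$-vanishing theorems for finite Albanese maps and iterated Kodaira fibrations. Green and Lazarsfeld [GL] proved Kollár's conjecture for varieties of maximal Albanese dimension.

The strongest general results are due to Deng and Wang. They proved the Hopf–Thurston inequality for projective manifolds with a large linear representation of $\pi_1$ [DW1]. They proved Kollár's conjecture when there is a generically large complex linear representation [DW2].

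For Kähler surfaces the sign inequalities follow from the classification, and a recent preprint [O1] announces the Singer conjecture in real dimension four. Miyaoka's inequality [Mi] gives $\chi(X,K_X)\ge0$ for threefolds with a Gorenstein minimal model. To my knowledge, both sign conjectures were open for general threefolds. The methods of [DW1, DW2] come from the linear case of the Shafarevich conjecture, and a counterexample to the general case of that conjecture has been announced [O2].

### New results

**Theorem A.** *Let $X$ be a compact Kähler threefold with a Kähler form that is exact on the universal cover. This holds, for example, if $X$ is aspherical. Then*
$$\chi(X,\Omega^1_X)\ge0\qquad\text{and}\qquad \chi(X)\le-2\chi(X,K_X)\le0 .$$
*If $X$ is of general type, then $\chi(X)\le -K_X^3/36<0$.*

**Theorem B.** *A smooth complex projective threefold with generically large fundamental group satisfies $\chi(X,K_X)\ge0$.*

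Both follow from one vanishing theorem.

**Theorem C.** *Let $(X,\omega)$ be a compact Kähler threefold with universal cover $Y$. Assume:*

* **(P)** *the pullback of $\omega$ is the Chern form of a Hermitian holomorphic line bundle $L$ on $Y$;*
* **(G)** *the positive-dimensional compact irreducible analytic subsets of $Y$ all lie in one set of measure zero.*

*Then $Y$ has no nonzero $L^2$ holomorphic forms of degree $0$, $1$ or $2$.*

The new case is degree $2$. An independent, arithmetic argument gives a result in all dimensions.

**Theorem D.** *Let $X$ be a compact Kähler $n$-fold and $Y\to X$ a connected regular covering with group $\Gamma$. Suppose that the image of $H^2(\Gamma;\mathbb Z)\otimes\mathbb R$ in $H^2(X;\mathbb R)$ contains a Kähler class. Suppose also that every central extension of $\Gamma$ by a finite cyclic group is sofic. Then $Y$ has no nonzero $L^2$ harmonic forms outside degree $n$. Consequently*
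$$(-1)^n\chi(X)\ge0,\qquad (-1)^{n-p}\chi(X,\Omega_X^p)\ge0\quad\text{for all }p.$$

The first hypothesis is automatic for the universal cover of an aspherical $X$. The second holds if $\Gamma$ is residually finite and good in the sense of Serre, because the extensions then split over subgroups of finite index. So the Singer conjecture holds for all aspherical compact Kähler manifolds with residually finite, good fundamental group.

We do not settle the unrestricted sign conjectures in dimension at least four. Nor do we settle the unrestricted Singer conjecture for Kähler threefolds, which Theorem C reduces to forms of type $(1,1)$.

### Outline of the proof of Theorem C

An $L^2$ holomorphic two-form $\alpha$ gives a closed positive form $\alpha\wedge\bar\alpha$ of finite mass. In [JZ, DW2] this form is tested against plurisubharmonic functions built from a linear representation. We test it against $L^2$ sections of $L$ instead.

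This reduces the problem to the case of a foliation of codimension one (§3). Imposing vanishing conditions at a sparse random set of points then produces a plurisubharmonic function of finite energy, which is constant along the leaves (§4). Since $Y$ is simply connected, two translates of this function are independent (§5). This forces many leaves to lie in compact subvarieties (§6).

## 2. Preliminaries

In §§2–6 we assume the hypotheses of Theorem C. Put $\Gamma=\pi_1(X)$, and fix a relatively compact open fundamental domain $F\subset Y$ with boundary of measure zero. We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $\omega_\varphi=\omega+dd^c\varphi$. We abbreviate plurisubharmonic to psh, and call a quasi-psh function $\varphi$ *$\omega$-psh* if $\omega_\varphi\ge0$. Standard facts on psh functions, Lelong numbers and $L^2$ estimates can be found in [De].

### 2.1. Functions of finite energy

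We use two known theorems.

1. (Gromov [G1]; Arapura–Bressler–Ramachandran [ABR].) If the universal cover of a compact Kähler manifold has a nonzero $L^2$ harmonic one-form, then it admits a proper holomorphic map onto the disc.
2. (Varopoulos; see [VSC].) A regular covering of a compact Riemannian manifold is nonparabolic unless its group is virtually $\mathbb Z^r$ with $r\le2$.

By (G), $Y$ is noncompact, so it has infinite volume. By (G) and the first theorem, it has no nonzero $L^2$ harmonic one-forms. This proves Theorem C in degrees $0$ and $1$.

Suppose a finite cover of $X$ has fundamental group $\mathbb Z^r$ with $1\le r\le2$. Then $r=2$ by Hodge theory, and the Albanese map lifts to a proper holomorphic map $Y\to\mathbb C$. This contradicts (G). So $Y$ is nonparabolic: for every relatively compact domain $D$,
$$\|f\|_{L^2(\gamma D)}\le C_D\|df\|_{L^2(Y)}\qquad(f\in C_c^\infty(Y),\ \gamma\in\Gamma).\tag{1}$$

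Let $\mathcal D$ be the space of real functions $f\in W^{1,2}_{\rm loc}(Y)$ with $df\in L^2$. Let $\mathcal D_0\subset\mathcal D$ be the completion of $C^\infty_c(Y)$ in the norm $\|df\|_{L^2}$. By orthogonal projection, an element of $\mathcal D$ is the sum of an element of $\mathcal D_0$ and a harmonic function of finite energy. The latter is constant, since its differential is an $L^2$ harmonic one-form. Together with (1), this gives
$$\mathcal D=\mathcal D_0\oplus\mathbb R,\qquad \mathcal D_0=\{f\in\mathcal D:\ \|f\|_{L^2(\gamma F)}\to0\text{ as }\gamma\to\infty\}.\tag{2}$$
In particular:

* $W^{1,2}(Y)\subset\mathcal D_0$;
* composition with a Lipschitz function vanishing at $0$ preserves $\mathcal D_0$;
* the product of a bounded element of $\mathcal D_0$ and a bounded element of $\mathcal D$ lies in $\mathcal D_0$.

### 2.2. Holomorphic sections

Since $Y$ is simply connected, each $\gamma\in\Gamma$ lifts to a holomorphic isometry of $L$, uniquely up to a scalar of modulus one. So $\Gamma$ acts projectively and unitarily on the Hilbert space $A$ of $L^2$ holomorphic sections of $L$. By the mean value inequality, every $s\in A$ is bounded and tends to zero at infinity.

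For a closed subspace $V\subset A$ with orthonormal basis $(s_i)$, put $B_V=\sum|s_i|^2$. If $V\ne0$, then $\log B_V$ is $\omega$-psh. The function $B_A$ is continuous and $\Gamma$-invariant. After replacing $L$ by a power and rescaling $\omega$, Hörmander's $L^2$ estimates give
$$0<\inf_Y B_A\le\sup_Y B_A=:\beta<\infty.\tag{3}$$
In particular $\dim A=\int_YB_A=\infty$. For $s\in A$ and $\varepsilon>0$, the function
$$\varphi_{s,\varepsilon}=\log(|s|^2+\varepsilon)$$
is smooth, bounded and $\omega$-psh.

### 2.3. Conservation of mass

**Lemma 2.1.** *Let $T$ be a closed positive $(2,2)$-current on $Y$ with $\int_Y\omega\wedge T<\infty$, and let $\varphi$ be $\omega$-psh.*

*(a) If $\varphi$ is bounded and one of $\varphi$, $T$ is smooth, then $\int_Y\omega_\varphi\wedge T=\int_Y\omega\wedge T$.*

*(b) If $\varphi$ is bounded above and $T$ is smooth, then $\int_Y\omega_\varphi\wedge T\le\int_Y\omega\wedge T$.*

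*Proof.* Partial sums of a $\Gamma$-periodic partition of unity give test functions $\zeta_j\uparrow1$. The forms $dd^c\zeta_j$ are uniformly bounded, and their supports leave every compact set. We have
$$\int\zeta_j\,\omega_\varphi\wedge T=\int\zeta_j\,\omega\wedge T+\int\varphi\,dd^c\zeta_j\wedge T,$$
and the last term tends to zero when $\varphi$ is bounded. This proves (a). For (b), apply (a) to $\max(\varphi,-j)$ and pass to the weak limit. ∎

Let $H$ be the Hilbert space of $L^2$ holomorphic two-forms on $Y$. They are closed, because $Y$ is complete Kähler. So Lemma 2.1 applies to $T=\alpha\wedge\bar\alpha$ for $\alpha\in H$.

**Corollary 2.2.** *If $u$ is a bounded psh function on $Y$, then $\partial u\wedge\alpha=0$ almost everywhere for all $\alpha\in H$.*

*Proof.* We may assume $u\ge0$. Then $u\in W^{1,2}_{\rm loc}$ and $dd^c(u^2)\ge2\,du\wedge d^cu$. Lemma 2.1(a) gives $\int dd^c(u^2)\wedge\alpha\wedge\bar\alpha=0$. ∎

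## 3. Reduction to a foliation

Assume from now on that $H\ne0$. We derive a contradiction in §6. Let $\rho\in\{1,2,3\}$ be the generic rank of the subsheaf $\mathcal E\subset\Omega_Y^2$ generated by $H$.

**Lemma 3.1.** $\rho\ne1$.

*Proof.* Suppose $\rho=1$. The sheaf $\mathcal E$ is coherent and $\Gamma$-invariant, so it descends to $X$. It is the product of an ideal sheaf and its saturation, which is invertible. Principalize this ideal by a modification $X'\to X$, and put $Y'=X'\times_XY$. Then $H$ generates an invertible subsheaf $\mathcal M$ of the pullback of the bundle $\Omega^2_Y$ to $Y'$. Give $\mathcal M$ a $\Gamma$-invariant metric.

By cocompactness there is $c>0$ such that
$$\sup_{\|\alpha\|=1}|\alpha(y)|_{\mathcal M}\ge c\qquad\text{for all }y\in Y'.$$
Division by a fixed nonzero holomorphic function is continuous for locally uniform convergence. Hence $|\alpha|_{\mathcal M}$ is bounded locally by a local $L^2$ norm of $\alpha$, with $\Gamma$-invariant constants. So $|\alpha|_{\mathcal M}\to0$ at infinity for each $\alpha\in H$.

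Take a general point $y\in Y$. Let $H_y\subset H$ be the hyperplane of forms vanishing at $y$, and let $\alpha_0$ be a unit vector orthogonal to it. Let $Z\subset Y'$ be the common zero set of the elements of $H_y$, viewed as sections of $\mathcal M$. On $Z$ we have $|\alpha_0|_{\mathcal M}\ge c$, so $Z$ is compact.

Near $y$, each $\alpha\in H_y$ equals $f\alpha_0$ with $f(y)=0$. Closedness gives $df\wedge\alpha_0=0$. So $f$ vanishes on the integral curve of the line field $\ker\alpha_0$ through $y$. Thus $Z$ has positive dimension at $y$, contrary to (G). ∎

**Lemma 3.2.** *We have $\rho=2$. Choose generically independent $\alpha_1,\alpha_2\in H$, and let $Y^\circ$ be the set where they are independent. Then the plane field $\ker\alpha_1+\ker\alpha_2$ on $Y^\circ$ is integrable.*

*Proof.* We first observe that no ball $B\subset Y$ admits a bound
$$\int_B\omega_\varphi\wedge\omega^2\le C\quad\text{for all smooth bounded $\omega$-psh functions $\varphi$ on }Y.\tag{4}$$
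Indeed, take $\varphi=\varphi_{s,\varepsilon}$ and let $\varepsilon\to0$. Then (4) bounds the volume in $B$ of the divisor of every nonzero $s\in A$. By Lelong's inequality it bounds the vanishing order of $s$ at the centre. This is impossible because $\dim A=\infty$.

If $\rho=3$, then a suitable sum $\sum_{j=1}^3\alpha_j\wedge\bar\alpha_j$ dominates a positive multiple of $\omega^2$ on some ball. Lemma 2.1 then gives (4). Hence $\rho=2$.

Put
$$T=\alpha_1\wedge\bar\alpha_1+\alpha_2\wedge\bar\alpha_2 .$$
Locally on $Y^\circ$ the plane field is the kernel of a nonvanishing holomorphic one-form $\eta$, and $\alpha_1,\alpha_2$ are a frame for the two-forms divisible by $\eta$. Suppose $\eta\wedge d\eta\ne0$ at a point $x$. Choose a test function $\zeta$ supported in the domain of $\eta$ and equal to $1$ near $x$. For $\varphi$ as in (4), Stokes' theorem gives
$$I:=\int\zeta^2\,d\eta\wedge d\bar\eta\wedge\omega_\varphi=-2\int\zeta\,(\partial\zeta\wedge\eta)\wedge d\bar\eta\wedge\omega_\varphi .$$
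The form $\partial\zeta\wedge\eta$ is a combination of $\alpha_1,\alpha_2$ with bounded coefficients. By Cauchy–Schwarz and Lemma 2.1,
$$I\le C\int\omega_\varphi\wedge T=C\int\omega\wedge T .$$
Near $x$ the forms $\alpha_1,\alpha_2,d\eta$ are a frame of $\Omega^2$. So (4) holds on a ball about $x$, a contradiction. ∎

By the Frobenius theorem, each point of $Y^\circ$ is the centre of a *foliated box*
$$P=\{|z_1|,|z_2|,|w|<3\}.$$
This means that the coordinates are defined near $\bar P\subset Y^\circ$ and the plane field is $\ker dw$. On $P$, the form $T$ is comparable to $\tau=dd^c|z|^2\wedge dd^c|w|^2$. By Lemma 2.1(b),
$$\int_P\omega_\varphi\wedge\tau\le C_0\quad\text{for every $\omega$-psh function $\varphi$ on $Y$ that is bounded above.}\tag{5}$$

## 4. A plurisubharmonic function of finite energy

Fix a foliated box $P$ with centre $x$. For positive integers $k$ and $N$, consider the ideal
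$$I_N=(z_1,z_2)^k+(w^N)\subset\mathcal O_{Y,x}.$$
Its colength $q$ is at most $k^2N$. We will fix $k$, so that the colength is linear in $N$.

**Lemma 4.1.** *For sufficiently large $k$ the following holds. Let $N\to\infty$ along a sequence, and let $V_N\subset A$ be nonzero closed subspaces whose germs at $x$ lie in $I_NL$. Then $N^{-1}\log B_{V_N}$ does not converge in $L^1_{\rm loc}(P)$ to a pluriharmonic function.*

*Proof.* Suppose it converges to $2\operatorname{Re}G$, with $G$ holomorphic. In a trivialization of $L|_P$, an orthonormal basis of $V_N$ defines a holomorphic map $\sigma_N:P\to\ell^2$. Put
$$f_N=\log\|e^{-NG}\sigma_N\|^2 .$$
Then $dd^cf_N=\omega+dd^c\log B_{V_N}$, and $f_N/N\to0$ in $L^1_{\rm loc}$. By the submean inequality, $f_N\le o(N)$ on the closed polydisc of radius $2$.

The Taylor coefficient of $z^aw^b$ in $e^{-NG}\sigma_N$ vanishes when $|a|<k$ and $b<N$. Cauchy's estimates therefore give
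$$\|e^{-NG}\sigma_N(z,w)\|\le e^{o(N)}\big(|z|^k+2^{-N}\big)\qquad(|z|\le1,\ |w|\le1).$$
Let $m_N(r)$ be the mean of $f_N$ over $\{|z|=r\}\times\{|w|<1\}$. The last estimate and the submean inequality give
$$m_N(2^{-N/k})\le-2N\log2+o(N),\qquad m_N(1)\ge-o(N).$$

The mean of $f_N$ over $|w|<1$ is a psh function of $z$. By (5), its Laplacian has bounded mass on the unit ball. The Lelong–Jensen formula and the monotonicity of Lelong ratios give
$$m_N(1)-m_N(r)\le C_1\log(1/r),$$
where $C_1$ depends only on $C_0$. Taking $r=2^{-N/k}$ yields $2\le C_1/k$. So any $k>C_1$ works. ∎

Fix such a $k$.

**Proposition 4.2.** *There is a nonconstant bounded psh function $u\in\mathcal D_0$.*

*Proof.* Put $a=\int_FB_A>0$. For large $N$, put $p=a/(2k^2N)$. Let $(\xi_\gamma)_{\gamma\in\Gamma}$ be independent $\{0,1\}$-valued random variables of mean $p$, and let $\Sigma=\{\gamma:\xi_\gamma=1\}$. Define
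$$V_\Sigma=\{s\in A:\ (\gamma^{-1}s)_x\in I_NL\ \text{ for all }\gamma\in\Sigma\},\qquad B_\Sigma=B_{V_\Sigma}.$$
Then $B_{\gamma\Sigma}(\gamma y)=B_\Sigma(y)$. The function $B_\Sigma(y)$ is jointly measurable, being a decreasing limit of the functions obtained from finite subsets of $\Sigma$.

*Step 1: many sections survive.* We claim that
$$\mathbb E\int_FB_\Sigma\ge a/2.\tag{6}$$
Projecting to $A$ and taking the prescribed jets at the points $\gamma x$, $\gamma\in\Sigma$, defines a bounded operator
$$L^2(Y,L)\longrightarrow\ell^2(\Sigma;\mathbb C^q)\subset\ell^2(\Gamma;\mathbb C^q).$$
Let $W$ be the partial isometry in its polar decomposition. Its initial space is $A\ominus V_\Sigma$. The numbers
$$\mu(\gamma,\gamma')=\mathbb E\,\|\mathbf 1_{\{\gamma'\}}W\mathbf 1_{\gamma F}\|^2_{\rm HS}$$
are invariant under simultaneous left translation of $\gamma$ and $\gamma'$. As in the mass transport principle [BLPS],
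$$\mathbb E\int_F(B_A-B_\Sigma)=\sum_\gamma\mu(1,\gamma)=\sum_\gamma\mu(\gamma,1)=\mathbb E\|\mathbf 1_{\{1\}}W\|^2_{\rm HS}\le pq\le a/2 .$$
This proves (6).

*Step 2: truncation.* Let $K\ge1$ be a constant, to be chosen in Step 3. Put $M=KN$ and
$$\psi=\max\{M^{-1}\log(B_\Sigma/\beta),\,-1\}.$$
Then $-1\le\psi\le0$ and $dd^c\psi\ge-\omega/M$. Convexity of the exponential gives $1+\psi\ge B_\Sigma/\beta-e^{-M}$. Put $\delta=a/(4\beta\operatorname{vol}F)$. By (6), the mean of $\mathbb E\psi$ over $F$ is at least $-1+2\delta-e^{-M}$.

The function $\mathbb E\psi$ descends to an $(\omega/M)$-psh function on the compact manifold $X$. So, along a subsequence $N\to\infty$,
$$\mathbb E\psi\to b\quad\text{in }L^1_{\rm loc},\qquad\text{where $b$ is a constant and }b\ge-1+2\delta.\tag{7}$$

We also have
$$dd^c(1+\psi)^2\ge2\,d\psi\wedge d^c\psi-2\omega/M .$$
Take expectations, descend to $X$, and integrate against $\omega^2$. The left side integrates to zero, so
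$$\mathbb E\int_F|d\psi|^2\le C/M,\tag{8}$$
where $C$ depends only on $(X,\omega)$.

*Step 3: conditioning on one point.* Define
$$v_N=\mathbb E[\psi\mid\xi_1=1],\qquad u_N=v_N-\mathbb E\psi=p^{-1}\,\mathbb E[(\xi_1-p)\psi].$$
Equivariance gives $u_N\circ\gamma^{-1}=p^{-1}\mathbb E[(\xi_\gamma-p)\psi]$. The variables $\xi_\gamma-p$ are orthogonal and have variance at most $p$. Apply Bessel's inequality to the $L^2$-valued random variables $\psi|_F$ and $d\psi|_F$. With (8), it gives
$$\int_Yu_N^2\le\frac{\operatorname{vol}F}{p},\qquad\int_Y|du_N|^2\le\frac{C}{pM}=\frac{2Ck^2}{aK}.$$
Thus $u_N\in\mathcal D_0$, with energy bounded independently of $N$. By (1), we can fix $K$ so large that the mean of $u_N$ over $P$ has absolute value at most $\delta$ for all $N$.

Pass to a subsequence along which (7) holds and $v_N$ converges in $L^1_{\rm loc}$ to a bounded psh function $v$. By weak compactness, $u=v-b$ lies in $\mathcal D_0$. The mean of $v$ over $P$ is at least $-1+\delta$.

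*Step 4: $u$ is nonconstant.* Suppose $v$ is constant, and condition on the event $\xi_1=1$. Since $dd^cv_N\to0$, the nonnegative random variable
$$\int_P(\omega/M+dd^c\psi)\wedge\omega^2$$
has expectation tending to zero. On the other hand, the mean of $\psi$ over $P$ is at least $-1+\delta/2$ with probability at least $\delta/2-o(1)$. So we can choose realizations $\Sigma_N\ni1$ for which the integral tends to zero and the mean is at least $-1+\delta/2$. In particular $V_{\Sigma_N}\ne0$.

The functions $M^{-1}\log(B_{\Sigma_N}/\beta)$ are nonpositive and $(\omega/M)$-psh, and their suprema on $P$ exceed $-1$. A subsequence converges in $L^1_{\rm loc}(Y)$ to a psh function $f$. By the choice of $\Sigma_N$, the function $\max(f,-1)$ is pluriharmonic on $P$ and is not identically $-1$ there. By the minimum principle it is greater than $-1$ throughout $P$. Hence $f$ itself is pluriharmonic on $P$. This contradicts Lemma 4.1. ∎

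## 5. Two translates are independent

Let $u$ be as in Proposition 4.2. By (2) and the submean inequality, $\limsup u\le0$ at infinity. The maximum principle then gives $u<0$ everywhere.

For each $t<0$, the open set $\{u<t\}$ has finite volume. To see this, take a smooth relatively compact domain $D\supset\bar F$. By (2), for all but finitely many $\gamma$ the function $(t/2-u)_+$ vanishes on at least half of $\gamma D$. For these $\gamma$, Poincaré's inequality gives
$$\operatorname{vol}(\{u<t\}\cap\gamma D)\le C_t\int_{\gamma D}|du|^2,$$
and the right side is summable.

**Lemma 5.1.** *Let $v\in\mathcal D$ be bounded and subharmonic, let $t\in\mathbb R$, and let $h\in\mathcal D_0$. If $dh=0$ almost everywhere on $\{v>t\}$, then $h=0$ almost everywhere on $\{v>t\}$.*

*Proof.* Put $v_t=(v-t)_+$ and $\kappa=\min(|h|,1)$. The function $\kappa v_t$ is a nonnegative element of $\mathcal D_0$, so it is a limit of nonnegative test functions. By hypothesis, $d(\kappa v_t)=\kappa\,dv_t$. Since $v_t$ is subharmonic,
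$$\int\kappa|dv_t|^2=\int\langle d(\kappa v_t),dv_t\rangle\le0 .$$
So $d(\kappa v_t)=0$, and (2) gives $\kappa v_t=0$. ∎

**Proposition 5.2.** *For some translate $u'=u\circ\gamma^{-1}$, the form $du\wedge du'$ is nonzero on a set of positive measure.*

*Proof.* Suppose not. Fix $x\in Y$ and a finite generating set $S$ of $\Gamma$. Since $u$ is negative and upper semicontinuous, there is $t<0$ such that one component $U$ of $\{u<t\}$ contains $x$ and all the points $\gamma^{-1}x$ with $\gamma\in S$.

Fix $\gamma\in S$, and put $u'=u\circ\gamma^{-1}$ and $U'=\gamma U$. Then $x\in U\cap U'$. We show that $U=U'$.

For $t<t'<0$, choose a smooth function $\zeta$ equal to $1$ on $(-\infty,t]$ and to $0$ on $[t',\infty)$. Put $f=\zeta(u)$ and $f'=\zeta(u')$. These are bounded elements of $\mathcal D_0$. The $L^2$ form $f'df$ is closed, because $du\wedge du'=0$. As $Y$ is simply connected, (2) gives $h\in\mathcal D_0$ with $dh=f'df$. Then $h'=ff'-h$ lies in $\mathcal D_0$ and satisfies $dh'=f\,df'$.

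The function $h$ is constant on $U$, and $h'$ is constant on $U'$. The two constants add up to $1$, as one sees on $U\cap U'$. So at least one of them is nonzero. By Lemma 5.1, $h$ vanishes almost everywhere on $\{u'>t'\}$, and $h'$ vanishes almost everywhere on $\{u>t'\}$. Hence either $u'\le t'$ almost everywhere on $U$, or $u\le t'$ almost everywhere on $U'$.

Let $t'\downarrow t$. By symmetry we may assume $u'\le t$ almost everywhere on $U$. The submean inequality gives this everywhere on $U$. Since $u'(x)<t$, the maximum principle gives $u'<t$ on $U$. Thus $U\subset U'$.

The sets $U$ and $U'$ have the same finite volume, so $u\le t$ almost everywhere on $U'$. The same argument now gives $U'\subset U$.

It follows that $U$ is $\Gamma$-invariant. But a nonempty invariant open set has infinite volume. This is a contradiction. ∎

## 6. End of the proof of Theorem C

Take $u'$ as in Proposition 5.2, and put $g=(u,u'):Y\to\mathbb R^2$. By Corollary 2.2, $du\wedge T=du'\wedge T=0$. So $\zeta(g)T$ is a closed positive current of finite mass for every nonnegative $\zeta\in C_c^\infty(\mathbb R^2)$. Lemma 2.1(a) gives an equality of finite measures on $\mathbb R^2$:
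$$g_*(\omega_{\varphi_{s,\varepsilon}}\wedge T)=g_*(\omega\wedge T)=:\nu\qquad\text{for all }s\in A,\ \varepsilon>0.\tag{9}$$

Choose a foliated box $P$ in which $du\wedge du'\ne0$ on a set of positive measure. By Corollary 2.2, $g|_P$ depends only on $w$. It is thus a $W^{1,2}$ map from a disc to $\mathbb R^2$ whose Jacobian is nonzero on a set of positive measure.

A Sobolev map agrees, together with its derivative, with a $C^1$ map outside a set of arbitrarily small measure [EG, Chapter 6]. By the inverse function theorem, there is therefore a compact set $E$ of positive area in the $w$-disc on which $g$ is continuous and injective.

Let $\Delta_w=\{|z|<1\}\times\{w\}$, and put
$$m_{s,\varepsilon}(w)=\int_{\Delta_w}\omega_{\varphi_{s,\varepsilon}}\wedge dd^c|z|^2 .$$
Since $T$ is comparable to $\tau$ on $P$, equation (9) gives
$$\int_{E'}m_{s,\varepsilon}(w)\,d\mathrm{Area}(w)\le C\,\nu(g(E'))\qquad\text{for every Borel set }E'\subset E .$$
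Because $g$ is injective on $E$, the right side is a finite measure on $E$. It does not depend on $s$ or $\varepsilon$. Let $\lambda\in L^1(E)$ be the density of its absolutely continuous part. Then $m_{s,\varepsilon}\le\lambda$ almost everywhere on $E$.

The space $A$ is separable, and $m_{s,\varepsilon}(w)$ is continuous in $s$. So for almost every $w\in E$,
$$m_{s,\varepsilon}(w)\le\lambda(w)<\infty\qquad\text{for all }s\in A\text{ and all rational }\varepsilon>0 .$$
Fix such a $w$ and let $\varepsilon\to0$. The zero divisors of all nonzero restrictions $s|_{\Delta_w}$ have uniformly bounded area. By Lelong's inequality, their vanishing orders at the centre are uniformly bounded. Hence the subspace $A_w\subset A$ of sections vanishing on $\Delta_w$ has finite codimension.

Let $Z_w\supset\Delta_w$ be the common zero set of $A_w$. On $Z_w$ we have $B_A=B_{A_w^\perp}$. The right side tends to zero at infinity, because $A_w^\perp$ is finite-dimensional. By (3), $Z_w$ is compact.

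The sets $\Delta_w$ obtained in this way fill a set of positive measure. This contradicts (G). Therefore $H=0$, and Theorem C is proved. ∎

## 7. Proofs of Theorems A and B

Write $h^{p,q}_{(2)}$ for the von Neumann dimension of the space of $L^2$ harmonic $(p,q)$-forms on $Y$. The Hodge star and conjugation give $h^{3,q}_{(2)}=h^{3-q,0}_{(2)}$. Under the hypotheses of Theorem C, Atiyah's $L^2$-index theorem [At] therefore yields
$$\chi(X,K_X)=\sum_q(-1)^qh^{3,q}_{(2)}=h^{3,0}_{(2)}\ge0.\tag{10}$$

**Proof of Theorem B.** An ample line bundle gives (P). Let $Z\subset Y$ be a compact irreducible analytic set of positive dimension, with image $Z'\subset X$. Then $Z^{\rm norm}$ is a compact connected component of $Y\times_X(Z')^{\rm norm}$. So $\pi_1((Z')^{\rm norm})$ has finite image in $\Gamma$. By hypothesis, all such $Z'$ lie in one countable union of proper subvarieties. This gives (G), and (10) applies. ∎

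**Proof of Theorem A.** Write $\omega=d\theta$ on $Y$, with $\theta$ real. Let $L_\varepsilon$ be the trivial Hermitian line bundle with connection $d-2\pi i\varepsilon\theta$. It is holomorphic, with Chern form $\varepsilon\omega$, so (P) holds. By Stokes' theorem, $Y$ has no compact analytic subset of positive dimension, so (G) holds. Thus Theorem C and (10) apply.

We use Gromov's device of twisting by $L_\varepsilon$ for small $\varepsilon>0$. Let $h^q(\varepsilon)$ be the integral over $F$ of $\sum_i|\alpha_i|^2$, where $(\alpha_i)$ is an orthonormal basis of the $L^2$ harmonic $L_\varepsilon$-valued $(2,q)$-forms. The $L^2$-index theorem for the projective action of $\Gamma$ ([G2, §2.3]; see also [Ba, Chapter 8]) states that
$$\sum_q(-1)^qh^q(\varepsilon)=\int_X\operatorname{ch}(\Omega^2_X)\,e^{\varepsilon[\omega]}\operatorname{td}(X).$$
It requires no bound on $\theta$, since the curvature is $\Gamma$-invariant.

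On $L_\varepsilon$-valued $(2,q)$-forms, the Bochner–Kodaira–Nakano identity reads $\Delta''=\Delta'+2\pi\varepsilon(q-1)$. As $Y$ is complete, $h^2(\varepsilon)=h^3(\varepsilon)=0$. Consequently
$$\chi(X,\Omega_X^2)\le\liminf_{\varepsilon\downarrow0}h^0(\varepsilon).$$

We claim that $h^0(\varepsilon)\to0$. The bundle $\Omega^2$ has rank three, so $\sum_i|\alpha_i(y)|^2\le3\sup_{\|\alpha\|=1}|\alpha(y)|^2$. If the claim fails, there are $\varepsilon_j\to0$ and $(2,0)$-forms $\sigma_j$ with
$$\|\sigma_j\|_{L^2}=1,\qquad\sup_F|\sigma_j|\ge c>0,\qquad\bar\partial\sigma_j=2\pi i\varepsilon_j\,\theta^{0,1}\wedge\sigma_j .$$
By elliptic estimates, a subsequence converges smoothly on compact sets. The limit is a nonzero $L^2$ holomorphic two-form, contrary to Theorem C. This proves the claim.

Hence $\chi(X,\Omega^2_X)\le0$. By Serre duality, $\chi(X,\Omega_X^1)=-\chi(X,\Omega^2_X)\ge0$, and
$$\chi(X)=\sum_p(-1)^p\chi(X,\Omega_X^p)=-2\chi(X,K_X)-2\chi(X,\Omega^1_X)\le-2\chi(X,K_X)\le0 .$$

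If $X$ is of general type, it is projective. It contains no rational curve, so $K_X$ is nef by Mori's cone theorem. Miyaoka's inequality $3K_X\cdot c_2\ge K_X^3$ [Mi] gives $\chi(X,K_X)=K_X\cdot c_2/24\ge K_X^3/72$. The last assertion follows. ∎

## 8. Proof of Theorem D

The idea is that hard Lefschetz conflicts with high divisibility of the Kähler class. For abelian varieties, a related use of hard Lefschetz appears in Bhatt–Schnell–Scholze [BSS].

Recall that a finitely generated group $G$ is *sofic* if the free group on its generators acts on finite sets $\Omega_i$ with the following property. The proportion of points fixed by a given word tends to $1$ if the word is trivial in $G$, and to $0$ otherwise.

**Proposition 8.1.** *Let $Y\to X$ be a connected regular $\Gamma$-covering of a finite simplicial complex, and let $e\in H^2(\Gamma;\mathbb Z)$. Suppose that for arbitrarily large $m$ the central extension of $\Gamma$ by $\mathbb Z/m$ with class $e \bmod m$ is sofic. Then cup product with $e$ is zero on the reduced $\ell^2$-cohomology of $Y$.*

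*Proof.* Order the vertices of $X$. Describe $Y$ by elements $g_{vw}\in\Gamma$, one for each edge $v<w$, satisfying $g_{uv}g_{vw}=g_{uw}$ on triangles. Lift them to the central extension of $\Gamma$ by $\mathbb Z=\langle z\rangle$ defined by $e$. Then
$$\hat g_{uv}\hat g_{vw}=z^{e(uvw)}\hat g_{uw},\tag{11}$$
where the integer cocycle $e(uvw)$ represents the pullback of $e$ to $X$.

*Step 1: finite models on which $e$ is divisible by $m$.* Fix $m$ as in the statement. The extension by $\mathbb Z/m$ is generated by $z$ and the $\hat g_{vw}$. Take a sofic approximation $(\Omega_i)$, with right actions.

Call a $z$-orbit *good* if it has $m$ elements and the relations (11) and $z\hat g_{vw}=\hat g_{vw}z$ hold at each of its points. Let $W_i$ be the set of good orbits. They cover a proportion of $\Omega_i$ that tends to $1$.

Define a simplicial complex $X_i$ with vertices $(v,c)$, where $v$ is a vertex of $X$ and $c\in W_i$. Its simplices are the tuples $((v_0,c_0),\dots,(v_j,c_j))$ such that $v_0<\dots<v_j$ is a simplex of $X$ and $c_a\hat g_{v_av_b}=c_b$ for all $a<b$. The projection $X_i\to X$ is locally injective.

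For a proportion of orbits tending to $1$, a given word preserves the orbit exactly when the word is trivial in $\Gamma$. Hence $X_i$ converges locally to $Y$ over $X$: for each $R$, the proportion of vertices whose $R$-ball agrees with the corresponding ball in $Y$ tends to $1$.

Choose a point $o_c$ in each good orbit $c$. Define a cochain $\theta\in C^1(X_i;\mathbb Z/m)$ on the edge from $(v,c)$ to $(w,c')$ by $o_c\hat g_{vw}=o_{c'}z^{\theta}$. Writing $\delta$ for the coboundary, relation (11) says that
$$e\equiv\delta\theta\pmod m\quad\text{on }X_i.$$

*Step 2: comparison of ranks.* Fix a degree $j$. On integer cochains of $X_i$, consider the maps $C^j\oplus C^{j+1}\to C^{j+1}\oplus C^{j+2}$ given by
$$D_e(a,b)=(\delta a,\ e\cup a+\delta b),\qquad D_0(a,b)=(\delta a,\ \delta b).$$
Modulo $m$ we have
$$D_e(a,b)=\big(\delta a,\ \theta\cup\delta a+\delta(b+\theta\cup a)\big).$$
So $D_e$ and $D_0$ differ modulo $m$ by automorphisms of the source and the target. Their cokernels modulo $m$ have the same order.

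Let $r_e,r_0$ be their ranks over $\mathbb Q$, and let $\ell$ be the rank of the target. The order of the torsion subgroup of $\operatorname{coker}D_e$ divides every $r_e\times r_e$ minor. The columns of $D_e$ have bounded length, so Hadamard's inequality bounds this order by $C^{|W_i|}$. The constant $C$ depends on $X$ and the cocycle $e$, but not on $m$ or $i$. Thus
$$m^{\ell-r_0}\le|\operatorname{coker}(D_0\bmod m)|=|\operatorname{coker}(D_e\bmod m)|\le m^{\ell-r_e}C^{|W_i|}.$$
It follows that $(r_e-r_0)/|W_i|\le\log C/\log m$.

*Step 3: passage to $Y$.* The approximation theorem of Lück [Lü], in the sofic form of Elek–Szabó [ES], says that the normalized ranks of a matrix over $\mathbb Z\Gamma$ along a sofic approximation converge to its von Neumann rank. By Step 1, our matrices agree with those of a sofic approximation of $\Gamma$ outside $o(|W_i|)$ rows and columns. So the corresponding operators on $\ell^2$-cochains of $Y$ satisfy
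$$\operatorname{rk}_\Gamma D_e-\operatorname{rk}_\Gamma D_0\le\log C/\log m .$$
Letting $m\to\infty$ gives
$$\dim_\Gamma\ker D_e\ge\dim_\Gamma\ker\delta_j+\dim_\Gamma\ker\delta_{j+1}.$$

The map $\ker D_e\to\ker\delta_j$ given by $(a,b)\mapsto a$ has kernel $\ker\delta_{j+1}$. By additivity and faithfulness of $\dim_\Gamma$, its image is dense. For $a$ in that image, $e\cup a=-\delta b$ is an $\ell^2$-coboundary. The proposition follows by continuity. ∎

**Proof of Theorem D.** By the $L^2$ de Rham theorem [Do], reduced $\ell^2$-cohomology is the space of $L^2$ harmonic forms. Under this identification, cup product with a class of $X$ is wedge product with a representing form, followed by harmonic projection.

By Proposition 8.1 and linearity, the given Kähler class $[\omega]$ acts by zero. If $\alpha$ is an $L^2$ harmonic form, then so is $\omega\wedge\alpha$, by the Kähler identities. Hence $\omega\wedge\alpha=0$. Wedge product with $\omega$ is pointwise injective in degrees below $n$, so $\alpha=0$ in those degrees. The Hodge star gives the degrees above $n$. The inequalities follow from Atiyah's $L^2$-index theorem. ∎
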